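\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Sine}{\mathrm{Sine}_1}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}

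\begin{document}

\title[Level statistics in Teichm\"uller balls]{The level statistics of hyperbolic surfaces in small Teichm\"uller balls for large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_n$ be any sequence of closed hyperbolic surfaces whose systoles and spectral gaps are bounded below, and which converges to the hyperbolic plane in the sense of Benjamini--Schramm. Congruence arithmetic surfaces are allowed. Choose $Y$ according to Weil--Petersson volume in a Teichm\"uller ball of arbitrarily small fixed radius about $X_n$. We prove that as $n\to\infty$:
\begin{enumerate}
\item the eigenvalues of $Y$ in any compact subinterval of $(\frac14,\infty)$ have the local statistics of the Gaussian Orthogonal Ensemble;
\item almost all of the corresponding eigenfunctions are locally Gaussian waves;
\item near its singularities in the killing rate, the derivative of the total mass of the Brownian loop measure has a universal limit law.
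\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a closed hyperbolic surface of genus $g$, with Laplace eigenvalues $0=\lambda_0<\lambda_1\le\cdots$. Brownian motion killed at rate $\kappa>0$ defines a loop measure $\mu_X^\kappa$, as in Lawler--Werner \cite{LW}. Let $|\mu_X^\kappa|$ be the mass of the non-contractible loops. The work of Wang--Xue \cite{WX} and Lemonde--Wang \cite{LeW} expresses it through the Selberg zeta function:
\begin{equation}\label{mass}
|\mu_X^\kappa|=-\log Z_X\Big(\tfrac12+\sqrt{\tfrac14+\kappa}\Big).
\end{equation}
Hou--Wu \cite{HW} studied the large genus limit of its Weil--Petersson average for fixed $\kappa>0$. The right-hand side of \eqref{mass} continues analytically to $\C\setminus(-\infty,0]$, with a singularity at each $\kappa=-\lambda_j$. To describe the total mass near the cut, one has to understand the spectrum on the scale $1/g$ of a single spacing.

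Bohigas--Giannoni--Schmit \cite{BGS} conjectured that on this scale a generic chaotic system with time-reversal symmetry behaves like the Gaussian Orthogonal Ensemble (GOE). Genericity is needed, since arithmetic surfaces are exceptions \cite{LuS}. For Weil--Petersson random surfaces, Rudnick \cite{Rud} and Rudnick--Wigman \cite{RW} obtained the GOE variance and Gaussian fluctuations of smooth eigenvalue counts. They let $g\to\infty$ before shrinking the window, so single spacings are not seen. For random regular graphs, GOE statistics were recently established by Bourgade--Huang \cite{BH} for slowly growing degree, and by OpenAI \cite{OAI} and He--Huang--Wang \cite{HHW} for fixed degree. In all these models the entire geometry is random.

Here the large-scale geometry is prescribed. We prove the large genus form of the conjecture for almost all small deformations of \emph{any} given sequence of expanders converging to the plane.

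Call a sequence $X_n$ of closed hyperbolic surfaces, of genus $g=g_n$, \emph{admissible} if
\begin{enumerate}
\item[(a)] the systole of $X_n$ is bounded below;
\item[(b)] $\lambda_1(X_n)$ is bounded below;
\item[(c)] for each $R$, the fraction of the area of $X_n$ where the injectivity radius is less than $R$ tends to $0$.
\end{enumerate}
These are the hypotheses of the quantum ergodicity theorem of Le Masson--Sahlsten \cite{LS}. Let $B(X_n,\eps)\subset\mathcal T_g$ be the ball for the Teichm\"uller metric $d_T$. Let $\P_n$ be the Weil--Petersson measure $dY$ on this ball, normalized to mass one. For a surface $Y$ and an energy $E=\frac14+r^2$ with $r>0$, the unfolded spectrum is
\[
\Xi_{Y,E}=\sum_j\delta_{D_E(\lambda_j(Y)-E)},\qquad D_E=(g-1)\tanh(\pi r).
\]
Point configurations carry the vague topology. We write $\Sine$ for the bulk limit of the GOE, with unit intensity.

In the next three theorems, $X_n$ is admissible, $I\subset(\frac14,\infty)$ is a compact interval, and $Y$ has law $\P_n$. The radius $\eps$ is any fixed number in $(0,\eps_0]$, where $\eps_0>0$ is an absolute constant.

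\begin{theorem}\label{main}
Let $\Phi$ be a bounded continuous function of point configurations. As $n\to\infty$:
\begin{enumerate}
\item $\displaystyle\frac1{|I|}\int_I\Phi(\Xi_{Y,E})\,dE\to\E\,\Phi(\Sine)$ in probability;
\item $\displaystyle\int_I\big|\E_n\Phi(\Xi_{Y,E})-\E\,\Phi(\Sine)\big|\,dE\to0$;
\item the empirical distribution of the spacings $D_{\lambda_j}(\lambda_{j+1}-\lambda_j)$, $\lambda_j\in I$, converges in probability to the Gaudin--Mehta spacing law of the GOE.
\end{enumerate}
\end{theorem}

For example, take the principal congruence covers of prime level of a closed arithmetic surface. They are admissible, and their deck groups force almost all spacings to be zero. Theorem \ref{main} shows that this anomaly is destroyed by a typical deformation, however small. Letting $\eps\to0$ slowly, we also see that every admissible sequence is within Teichm\"uller distance $o(1)$ of a sequence with GOE statistics.

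For $v\in T^1Y$, let $\pi_v:\D\to Y$ be the covering map sending a fixed unit vector at $0$ to $v$. Let $A=4\pi(g-1)$, and let $u_j$ be any real orthonormal eigenbasis of $Y$. The second result is Berry's random wave conjecture for almost all eigenfunctions, in the form proposed by Abert--Bergeron--Le Masson \cite{ABL}.

\begin{theorem}\label{berry}
With probability tending to one, the following holds for all but $o(g)$ of the $\lambda_j\in I$. For uniform $v\in T^1Y$, the law of $\sqrt A\,u_j\circ\pi_v$ is within $o(1)$, in the weak topology, of the isometry-invariant centered Gaussian eigenfunction on $\D$ with eigenvalue $\lambda_j$ and variance one.
\end{theorem}

The third result returns to the loop measure.

\begin{theorem}\label{loop}
Let $E$ be uniform in $I$ and independent of $Y$. Put $\kappa=-E-\zeta/D_E$. Then, as holomorphic functions on $\Im\zeta>0$,
\[
\frac{d}{d\zeta}|\mu_Y^{\kappa}|\ \longrightarrow\ \lim_{T\to\infty}\sum_{x\in\Sine,\ |x|\le T}\frac1{x-\zeta}-i\pi\qquad\text{in law}.
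\]
\end{theorem}

\begin{rem*}
We prove the theorems with $dY$ replaced by $e^{U_n}dY$, where $U_n$ is any $O(g)$-Lipschitz function for $d_T$. This includes Lebesgue measure in Bers coordinates. The arguments use compactness and give no rate. Part (2) of Theorem \ref{main} allows an exceptional set of energies of vanishing measure. Nothing is claimed about the high energy limit on a fixed surface.
\end{rem*}

The proof rests on integration by parts along one vector field $V$, which deforms $Y$ near a marked point. On the disc this deformation is trivial, and it acts on eigenfunctions through a vector field on the circle at infinity. From this we deduce, in order, that approximate eigenfunctions are Gaussian, that the resolvent is close to that of the disc above the scale $1/g$, and that on the scale $1/g$ it has a unitary symmetry.

Several ideas come from earlier work. Theorem \ref{gauss} is modeled on a theorem of Backhausz--Szegedy \cite{BS} for random regular graphs, though their counting proof is not available here. Microscopic limits with Gaussian marks appear in \cite{OAI,HHW}, and \cite{OAI} uses the orthogonal invariance of the marks to enlarge a symmetry. Lemma \ref{residue} follows Ratner's method \cite{Rat}. The mean value argument in Lemma \ref{tail} is as in Aizenman--Warzel \cite{AW}. Recovering a point process from the corners of an infinite matrix is an idea found in Borodin--Olshanski \cite{BO}.

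\subsection*{Notations}
The relation $f_1\prec f_2$ means $f_1\le Cf_2$ with $C$ independent of $n$. The average over $v\in T^1Y$ is $\av{\cdot}$. The \emph{bilinear} $L^2$ pairing is $(\cdot,\cdot)$, and $\|\cdot\|$ is the $L^2$ norm. For a function $f$ on $\D$, we let $f^v$ be its sum over the fibers of $\pi_v$. Geodesic polar coordinates on $\D$ are $(t,\theta)$. Infinite matrices converge entrywise. We fix a smooth $\vartheta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection*{Plan of the paper}
Section \ref{s2} collects background and constructs the integration by parts formula. Section \ref{s3} treats approximate eigenfunctions, and Section \ref{s4} treats the resolvent above the scale of a spacing. The three theorems are proved in Section \ref{s5}.

\section{Preliminary}\label{s2}

A quasiconformal map between hyperbolic surfaces is homotopic to a bi-Lipschitz map whose constant depends only on the dilatation \cite{DE}. So (a)--(c) hold uniformly for $Y\in B(X_n,1)$. We only consider such $Y$.

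\subsection{Resolvents and waves}
We refer to \cite{Hel} for harmonic analysis on $\D$. For $E=\frac14+r^2\in I$ put
\[
s=\tfrac12+ir,\qquad\rho=\rho(E)=\tfrac14\tanh(\pi r).
\]
Let $G(z)=(\Delta-z)^{-1}$ on $Y$, and let $G_0(z)$ be the resolvent on $\D$. Away from the diagonal, the kernel of $G_0(z)$ and its derivatives are $O(e^{-d/2})$ at distance $d$, uniformly for $\Re z\in I$ and $0<\Im z\le1$. The limit $G_0=G_0(E+i0)$ is asymptotic to a multiple of $e^{-\bar sd}$. Its imaginary part is $\rho\,\omega(d)$, where
\[
\omega(t)=\mathbf c\,e^{-st}+\bar{\mathbf c}\,e^{-\bar st}+O(e^{-3t/2}),\qquad\mathbf c\ne0,
\]
is the spherical function.

For fixed non-real $z$, a truncation of $G_0(z)$ is a parametrix for $G(z)$ near points of large injectivity radius. By (a), the kernel of $(\Delta+1)^{-2}$ on $Y$ is bounded. With (c), these facts give the usual Weyl law, uniformly in $Y$:
\begin{equation}\label{weyl}
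\frac1A\int_Y\big(G(z)-G_0(z)\big)(y,y)\,dy\to0,\qquad
\frac1A\sum_jf(\lambda_j)\to\frac1\pi\int_{1/4}^\infty f\rho,
\end{equation}
for continuous $f=O(\lambda^{-2})$.

A \emph{wave} is a solution of $\Delta\phi=E\phi$ on $\D$. Separation of variables gives
\[
\rho\,\omega(d(x,y))=\sum_{a\ge0}p_a(x)p_a(y).
\]
Here $p_0$ is radial, and the other real waves $p_a$ have angular factors $\cos\theta,\sin\theta,\cos2\theta,\dots$. Every wave is a sum $\sum\phi_ap_a$. Choose smooth real $f_a$ supported in the unit ball, with the same angular factors, such that $(f_a,p_b)=\delta_{ab}$. We take $f_a$ to be a fixed function times a scalar continuous in $E\in I$. For any distribution $\phi$ we put $\phi_a=(\phi,f_a)$.

A random wave is \emph{stationary} if its law is invariant under $\mathrm{PSU}(1,1)$. If it is square integrable, its covariance is a multiple of $\omega$. The $\phi_a$ are then orthogonal with equal variances. A \emph{Gaussian wave} is a stationary centered Gaussian wave with values in $\R^k$, possibly degenerate. Equivalently, the $\phi_a$ are i.i.d.\ centered Gaussian vectors.

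A finite combination $\phi$ of the $p_a$ has an expansion
\[
\phi(t,\theta)=b(\theta)e^{-st}+\tilde b(\theta)e^{-\bar st}+O(e^{-3t/2}).
\]
We call $b$ its \emph{boundary value}. An isometry $\gamma$ acts by $b\mapsto|\gamma'|^sb\circ\gamma$, which is an irreducible unitary representation on $L^2(S^1)$. By Schur's lemma, the boundary values of the $p_a$ are orthogonal and have equal norms. Hence, for a square integrable stationary wave, $b(h)=\int bh\,d\theta$ is defined for all $h\in L^2(S^1)$, and $\E|b(h)|^2$ is a multiple of $\|h\|^2$. For a real vector field $\xi\partial_\theta$ on $S^1$, the operator
\[
L^s_\xi b=\xi b'+s\xi'b
\]
is skew-Hermitian.

\subsection{Local deformations}
A tangent vector to $\mathcal T_g$ at $Y$ is a trace-free, divergence-free symmetric $2$-tensor $e$. The Weil--Petersson metric is a multiple of the $L^2$ product \cite{Tro}. Let $D_e$ denote differentiation along a path of hyperbolic metrics $\mathsf h$ with $\dot{\mathsf h}=e$. Points are kept fixed, and unit vectors move by $\dot v=-ev/2$. Area and Liouville measure are preserved to first order, and
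\begin{equation}\label{var}
D_e\Delta=B_e:=\dv(e\nabla)=e\cdot\nabla^2,\qquad D_eG=-GB_eG,\qquad D_ef^v=(\nu f)^v.
\end{equation}
Here $-\nu$ is the variation of $\pi_v$. Thus $\nu$ is the divergence-free field on $\D$ with $L_\nu\mathsf h=\pi_v^*e$, $\nu(0)=0$ and $\nabla\nu(0)$ symmetric. On each ball about $0$ it depends linearly and continuously on $\pi_v^*e$.

Let $e_\alpha$ be an orthonormal basis of the tangent space at $Y$. On the space of pairs $(Y,v)$ we define
\[
e_v=\sum_\alpha e_\alpha(v,v)\,e_\alpha,\qquad V=D_{e_v},\qquad B=B_{e_v}.
\]
The tensor $e_v$ is the Bergman kernel of quadratic differentials. It is the Poincar\'e series of the corresponding kernel $e_0=c\Re(dx^2)$ on the disc, where $c>0$ \cite{Kra}. Note that $|e_0|\prec e^{-2t}$. So $\pi_v^*e_v\to e_0$ locally smoothly as the injectivity radius at $v$ tends to infinity.

We use two weights on $Y$, namely $w=(\cosh^{-3/2}t)^v$ and $w_*=(\cosh^{-5/4}t)^v$. They change by bounded factors over bounded distances. By (a) and unfolding,
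\begin{equation}\label{w}
|\nabla^je_v|\prec w\le w_*\prec1,\qquad\int_Yw_*\prec1,\qquad A\av{w_*(y)}\prec1\quad(y\in Y).
\end{equation}
Since $e_v$ is bounded, distances in the universal cover satisfy $|Vd|\prec d$. H\"older's inequality gives
\begin{equation}\label{Vw}
|Vw|\prec w^{3/4}w_*^{1/4}.
\end{equation}
Local elliptic estimates give $\|w^{-1/2}Bu\|\prec\|w^{1/2}\Delta u\|+\|w^{1/2}u\|$. Hence, for bounded $z$,
\begin{equation}\label{ell}
\|w^{-1/2}BGw^{1/2}\|_{\rm op}\prec1+\|w^{1/2}Gw^{1/2}\|_{\rm op}.
\end{equation}

Direct differentiation shows that the field $\nu$ attached to $e_0$ has complex velocity
\[
\nu_0=\frac c8\Big(\bar x\big(1-|x|^2+\tfrac13|x|^4\big)-\tfrac13x^3\Big).
\]
In particular $B_0:=B_{e_0}=[\nu_0,\Delta]$. So if $\phi$ is a finite combination of the $p_a$, then
\[
\mathbf a\phi=-\nu_0\phi-G_0B_0\phi
\]
is again a wave.

\begin{lemma}\label{model}
\begin{enumerate}
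\item On boundary values, $\mathbf a$ is a nonzero real multiple of $L^s_{\sin2\theta}$. In the basis $p_a$ we have $\mathbf a=J-iC$, where $J$ is real antisymmetric and $C_{ab}=(p_a,B_0p_b)$. Both matrices are banded.
\item In the Fourier basis $e^{il\theta}$ we have $C=C_++C_+^*$. Here $C_+$ sends mode $l$ to mode $l+2$, with a coefficient of modulus $c'/|(l+s)(l+1+s)|$, and $c'>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The field $\nu_0$ is smooth on the closed disc. On the circle it equals $\xi\partial_\theta$ with $\xi=-\frac c{12}\sin2\theta$. As it preserves area, it equals $\xi\partial_\theta-\xi'\partial_t$ up to coefficients $O(e^{-t})$. The function $B_0\phi$ is $O(e^{-5t/2})$ and has finitely many Fourier modes. So $G_0B_0\phi$ has no $e^{-st}$ term, and $\mathbf a$ acts on $b$ as $-L^s_\xi$. This operator is skew-Hermitian and $\Im G_0=\sum p_a\otimes p_a$, which proves (1).

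The conjugate operator $J+iC$ acts on $\tilde b$ as $-L^{\bar s}_\xi$. If $b=e^{il\theta}$, then $\tilde b=j_le^{il\theta}$. Equivariance under the complexified Killing field $e^{i\theta}\partial_\theta$ gives $(l+s)j_{l+1}=(l+\bar s)j_l$. So the entry of $C$ from $l$ to $l+2$ is a fixed nonzero multiple of
\[
(l+2s)-(l+2\bar s)\frac{j_l}{j_{l+2}}=\frac{-4irE}{(l+\bar s)(l+1+\bar s)}.\qedhere
\]
\end{proof}

\begin{lemma}\label{div}
The divergence of $V$, with respect to $dY$ times Liouville measure, is uniformly bounded over $B(X_n,1)$.
\end{lemma}

\begin{proof}
Let $\Theta(Y,v)$ be smooth with compact support. Define a trace-free tensor $T$ on $Y$ by requiring $(T,e)=A\av{\Theta\,e(v,v)}$ for all trace-free $e$. Decompose
\[
T=T_0+T_1,\qquad\dv T_0=0,\qquad T_1=L_Z\mathsf h-(\dv Z)\mathsf h.
\]
Then $T_0$ is a vector field on $\mathcal T_g$.

A product of three trace-free symmetric $2\times2$ matrices has trace zero. Hence $D_e$ followed by projection to the tangent space is a metric connection. It is torsion-free, so it is the Levi-Civita connection. The divergence of $T_0$ on $\mathcal T_g$ is therefore $\sum_\alpha(D_{e_\alpha}T_0,e_\alpha)$.

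Under $D_e$, the trace-free part of $v^\flat\otimes v^\flat$ changes by a multiple of $\mathsf h$. So $\sum_\alpha(D_{e_\alpha}T,e_\alpha)=A\av{V\Theta}$. Using $e^2=\frac12|e|^2\Id$, we also have
\[
(D_eT_1,e)=\big(L_Ze-(\dv Z)e,\,e\big)=\tfrac12\int_YZ|e|^2=-\tfrac12\int_Y|e|^2\dv Z.
\]
Commuting covariant derivatives gives $\dv\dv T=-(\Delta+2)\dv Z$. Put $\beta=\sum_\alpha|e_\alpha|^2$. The divergence of $T_0$ is then
\[
A\av{V\Theta}-\tfrac12\big(\nabla^2(\Delta+2)^{-1}\beta,\,T\big).
\]
Its integral over $\mathcal T_g$ vanishes. Thus $-2\dv V$ is the trace-free Hessian of $(\Delta+2)^{-1}\beta$, evaluated at $(v,v)$. The Poincar\'e series and (a) show that $\beta$ is bounded in $C^1$. Now apply the maximum principle and Schauder estimates.
\end{proof}

\subsection{Volumes of Teichm\"uller balls}
Let $\Vol$ be the measure $e^{U_n}dY$.

\begin{lemma}\label{vol}
There is an absolute constant $\eps_0>0$ such that for $\eps\le\eps_0$ and $0\le t\le\eps/4$,
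\[
\Vol B(X_n,\eps+t)\le e^{C_1gt}\Vol B(X_n,\eps),
\]
with $C_1$ independent of $n$ and $t$.
\end{lemma}

\begin{proof}
We use two classical facts \cite{Hub}. The Bers embedding based at $X_n$ realizes $\mathcal T_g$ as a domain in a complex normed space, lying between the balls of radii $1$ and $3$ about $X_n=0$. Moreover $d_T$ is the Kobayashi metric of this domain. So on the norm ball of radius $\frac12$, the Teichm\"uller norm is comparable to the ambient norm, with absolute constants.

Let $e^\Lambda$ be the density of $dY$ with respect to Lebesgue measure. We first bound the oscillation of $\Lambda$ on this ball. The Teichm\"uller unit ball in $T_Y\mathcal T_g$ lies in an $L^2$ ball of radius $O(\sqrt A)$, whose volume is $e^{O(g)}$. Conversely, by interior estimates it contains a set $\{e:|e(v,v)|\le c_0\text{ for }v\in\mathcal N\}$, where $\mathcal N\subset T^1Y$ is a fine net of $O(g)$ points.

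\v Sid\'ak's inequality \cite{Sid} says that the Gaussian measure of an intersection of symmetric slabs is at least the product of their measures. Our slabs have widths bounded below, because $\|e_v\|\prec1$. So the set has standard Gaussian measure, and hence volume, at least $e^{-O(g)}$. Therefore $\Lambda$ has oscillation $O(g)$.

The Weil--Petersson metric is K\"ahler, so $-i\partial\bar\partial\Lambda$ is its Ricci form. The Ricci curvature is negative, and by Teo \cite{Teo} it is bounded below in terms of the systole alone. So on every complex line, $\Lambda$ has Laplacian $O(g)$. The interior gradient estimate shows that $\Lambda$ is $O(g)$-Lipschitz on the norm ball of radius $\frac14$.

Let $d=d_T(X_n,Y)\le2\eps_0$, and let $\psi$ be the Teichm\"uller disc with $\psi(0)=0$ and $\psi(\tanh d)=Y$. Its Taylor coefficients have norm at most $3$. For $0\le u\le1$ this gives
\[
(1-u)Y=\psi\big((1-u)\tanh d\big)+O(ud^2).
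\]
If $\eps_0$ is small, then $d_T(X_n,(1-u)Y)\le(1-u/2)d$. With $u=2t/(\eps+t)$, the dilation by $1-u$ maps $B(X_n,\eps+t)$ into $B(X_n,\eps)$. It distorts $\Vol$ by a factor $e^{O(gu)}$.
\end{proof}

\subsection{Integration by parts}
For a large constant $L_0$, define a probability density $p$ by
\[
p\propto q^ge^{U_n},\qquad q=\min\big\{1,\ \big(1-L_0(d_T(X_n,Y)-\eps)\big)_+\big\}.
\]
By Lemma \ref{vol}, the measure $\P=p\,dY$ is within $O(C_1/L_0)$ of $\P_n$ in total variation. \emph{It therefore suffices to prove the theorems for $\P$, with $L_0$ fixed.} The same lemma gives $\E[q^{-g}]\le e^{O(g)}$. From now on $v$ is uniform in $T^1Y$.

\begin{lemma}\label{ibp}
For each small $\tau>0$ there are functions $\chi,\sigma$ of $(Y,v)$ with $0\le\chi\le1$, $|\sigma|\prec1/\tau$ and $\av\sigma=0$, such that
\begin{equation}\label{IBP}
\E[\chi\,V\Theta]=\E[\sigma\Theta]
\end{equation}
for all locally Lipschitz $\Theta$. Suppose that $\Q=f\P$ is a probability measure, where $f=f(Y)>0$ is $C^1$, $f\le e^{O(g)}$ and $\E_\Q|V\log f|\prec1$. Then $\E_\Q[1-\chi]\prec\tau$. This applies in particular to $\Q=\P$.
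\end{lemma}

\begin{proof}
Let $\Phi_t$ be the flow of $V$. Near the support of $p$ it has bounded Teichm\"uller speed, so it exists for a fixed short time. Its Jacobian is bounded above and below by Lemma \ref{div}. Take an even smooth probability density $k$ supported in $[-\tau,\tau]$ with $\int|k'|\prec1/\tau$. Put
\[
p_*=\inf_{|t|\le\tau}p\circ\Phi_t,\qquad\tilde p=\int k(t)\,p_*\circ\Phi_t\,dt.
\]
Then $\tilde p\le p$ and $|V\tilde p|\prec p/\tau$. Identity \eqref{IBP} holds with $\chi=\tilde p/p$ and $\sigma=-(V\tilde p+\tilde p\dv V)/p$. Rotating $v$ by a right angle reverses $V$. So it preserves $\tilde p$ and changes the sign of $\sigma$, whence $\av\sigma=0$.

The differential of a $1$-Lipschitz function for $d_T$ is the pairing with a tangent tensor $e$ of $L^1$ norm $O(1)$. Its value on $e_v$ is $e(v,v)$. Hence $\av{|V\log p|}\prec1/q$, and
\[
\E_\Q|V\log p|\prec(\E_\Q q^{-g})^{1/g}\prec1.
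\]
It follows that $\int\av{|V(fp)|}\,dY\prec1$. Integrate this along the flow. Outside a set of $\Q$-measure $O(\tau)$, we get $(fp)\circ\Phi_t\ge fp/2$ for all $|t|\le2\tau$. At such points,
\[
(1-\chi)fp\le fp\int_{-2\tau}^{2\tau}|V\log p|\circ\Phi_t\,dt\le2\int_{-2\tau}^{2\tau}\big(fp\,|V\log p|\big)\circ\Phi_t\,dt.
\]
The right-hand side has total integral $O(\tau)$.
\end{proof}

\subsection{The sine process}\label{s-sine}
We need the following facts \cite{Meh}. The circular orthogonal ensemble (COE) is the unique law on symmetric unitary $M\times M$ matrices that is invariant under $S\mapsto USU^T$ for all $U\in\mathrm U(M)$. If $\theta_l\in(-\pi,\pi]$ are its eigenangles, then $\sum\delta_{M\theta_l/2\pi}\to\Sine$ in law. The process $\Sine$ is stationary and symmetric, with logarithmic number variance. It is mixing under translations, since its Pfaffian kernel vanishes at infinity.

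\section{The local law of approximate eigenfunctions}\label{s3}

This section proves the following statement.

\begin{theorem}\label{gauss}
There are sets $\mathcal G_n\subset\mathcal T_g$ with $\P(\mathcal G_n)\to1$ and the following property. Along any subsequence, let $Y\in\mathcal G_n$, let $E_n\to E\in I$, and let $u:Y\to\R^k$ satisfy
\[
\|u\|^2\prec A,\qquad\|(\Delta-E_n)u\|^2=o(A).
\]
Then every limit in law of $u\circ\pi_v$ is a Gaussian wave.
\end{theorem}

\subsection{A characterization of Gaussian waves}
Let $\phi$ be a square integrable stationary wave with values in $\C^k$. Let $\cI$ be the $\sigma$-field of isometry-invariant events. If $F(\phi)$ is invariant under rotations about $0$, write $F(x)=F(\phi\circ\gamma)$, where $\gamma(0)=x$. The Laplacian in $x$ defines a non-negative self-adjoint operator $\Delta$ on the rotation-invariant square integrable functionals. Let $\Pi$ be the projection onto its $E$-eigenspace. For $S\in L^2$ put
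\[
c_S(x)=\E[S\,F(x)].
\]

For a function $c(t)$, let $\hat c(u)=\int_1^\infty e^{ut}c(t)\,dt$, continued analytically. Put
\[
\Res_\pm c=\lim_{\delta\downarrow0}\delta\,\hat c(\tfrac12\pm ir-\delta).
\]
If $c=\alpha_+e^{-st}+\alpha_-e^{-\bar st}+o(e^{-t/2})$, then $\Res_\pm c=\alpha_\pm$.

\begin{lemma}\label{residue}
Let $c(t)$ be a Fourier coefficient in $\theta$ of $c_S(t,\theta)$. Then $\hat c$ continues to $\Re u<\frac12$, $\Im u\neq0$. The limits $\Res_\pm c$ exist, and they do not change when $F$ is replaced by $\Pi F$.
\end{lemma}

\begin{proof}
Write $c=c^F$, and let $l$ be the Fourier mode. For $H$ in the domain of $\Delta$, the function $c^H$ and its derivative are bounded by a multiple of the graph norm of $H$. Moreover,
\[
c^{\Delta H}=-(c^H)''-\coth t\,(c^H)'+\frac{l^2}{\sinh^2t}\,c^H.
\]
Put $\ell_u(H)=\hat c^{\,\Delta H}(u)-u(1-u)\hat c^{\,H}(u)$ for $\Re u<0$, and integrate by parts. Only boundary terms at $t=1$ and integrals against $O(e^{(\Re u-2)t})$ remain. So $\ell_u$ extends to a holomorphic family of graph-norm bounded functionals on $\Re u<2$. The formula
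\[
\hat c^{\,F}(u)=\ell_u\big((\Delta-u(1-u))^{-1}F\big)
\]
gives the continuation. At $u=\frac12\pm ir-\delta$, the spectral theorem shows that $\delta(\Delta-u(1-u))^{-1}F$ tends in graph norm to a fixed multiple of $\Pi F$.
\end{proof}

A \emph{cylinder function} is a smooth function of finitely many $\phi_a$, bounded together with its derivatives. Let $\cL F$ be its derivative in the direction $\mathbf a\phi$.

\begin{proposition}\label{stein}
Suppose that each component of $\phi(0)$ is an $L^2$ limit of bounded variables $U$ satisfying
\begin{equation}\label{score}
|\E[U\,\cL F]|\le C_U\,(\E|F|^2)^{1/2}\qquad\text{for all cylinder functions }F.
\end{equation}
Then, conditionally on $\cI$, the wave $\phi$ is centered Gaussian.
\end{proposition}

\begin{proof}
Let $\cL_\xi$ be the derivation sending $b(h)$ to $b(L^{\bar s}_\xi h)$. Take $\xi=\sin2\theta$. By Lemma \ref{model} and \eqref{score}, there is $S\in L^2$ with
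\begin{equation}\label{riesz}
\E[U\cL_\xi F]=\E[SF].
\end{equation}
By approximation, this also holds for functions of $b(h_1),\dots,b(h_m)$ with arbitrary smooth $h_i$.

\emph{Step 1: a distant test function.} Let $F$ be a rotation-invariant cylinder function, and let $x=(t,\theta)$. We obtain $F(x)$ from $F$ by replacing each $h_i$ with $h_i^x=|\gamma_x'|^{\bar s}h_i\circ\gamma_x$. Here $\gamma_x$ is the translation taking $x$ to $0$, so that
\[
|\gamma_x'(\theta')|=\big(\cosh t-\sinh t\cos(\theta'-\theta)\big)^{-1}.
\]
The Killing field $\xi_\theta(\theta')=\xi(\theta)+\xi'(\theta)\sin(\theta'-\theta)$ satisfies $\cL_{\xi_\theta}F(x)=-(\xi\partial_\theta-\xi'\partial_t)F(x)$. So \eqref{riesz} gives
\begin{equation}\label{far}
c_S+(\xi\partial_\theta-\xi'\partial_t)c_U=\E[U\cL_{\xi-\xi_\theta}F(x)].
\end{equation}

The field $\xi-\xi_\theta$ vanishes to second order at $\theta$. Hence the functions $e^{\bar st}L^{\bar s}_{\xi-\xi_\theta}h^x$ are uniformly bounded. As $t\to\infty$ they converge in $L^2(S^1)$ to $h(\theta+\pi)k_\theta$, where $k_\theta$ is bounded and does not depend on $h$.

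Expand the right side of \eqref{far} by the chain rule. By the Howe--Moore theorem, the translated derivatives of $F$ converge weakly to their conditional expectations given $\cI$. By rotation invariance, we may then replace $h_i(\theta+\pi)$ by the mean of $h_i$. So the right side of \eqref{far} equals
\[
\alpha_+(\theta)e^{-st}+\alpha_-(\theta)e^{-\bar st}+o(e^{-t/2}),
\]
with bounded convergence in $\theta$.

Each $\alpha_\pm(\theta)$ has the form $\E[\mathcal DF]$, where $\mathcal D$ is a first order derivative in the coordinates $\phi_0,\bar\phi_0$. Its coefficients are multiples of $\E[U\,b(k_\theta)\mid\cI]$ or $\E[U\,\overline{b(k_\theta)}\mid\cI]$. They are $\cI$-measurable, do not depend on $F$, and vary continuously in $L^1$ with $U\in L^2$.

\emph{Step 2: eliminating $S$.} Integrate \eqref{far} against $\cos2\theta$ and apply $\Res_\pm$. Note that $\Res_\pm c'=-(\frac12\pm ir)\Res_\pm c$. So by Lemma \ref{residue}, we may replace $F$ by $\Pi F$ on the left. Then $c_S$ and $c_U$ become waves.

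The second Fourier mode of a wave is a multiple of $\omega''-\coth t\,\omega'$. So the contribution of $S$ to $(\Res_+,\Res_-)$ lies on the line spanned by
\[
\big(\mathbf c\,s(s+1),\ \bar{\mathbf c}\,\bar s(\bar s+1)\big).
\]
Apply a nonzero linear form that vanishes on this line. The resulting identity is continuous in $U\in L^2$, so we may take $U$ to be a component of $\phi(0)$.

Then $\Pi U=U$ and $c_U=\E[UF]\,\omega$. The contribution of $U$ is a nonzero multiple of $\E[UF]\,(\mathbf c\,s,\bar{\mathbf c}\,\bar s)$. Since $s\ne\bar s$, the vector $(\mathbf c\,s,\bar{\mathbf c}\,\bar s)$ is not on the line. We obtain
\begin{equation}\label{st}
\E[\phi(0)F]=\E[\mathcal DF],
\end{equation}
where $\mathcal D$ is a vector of first order derivatives in $\phi_0,\bar\phi_0$, with integrable $\cI$-measurable coefficients.

\emph{Step 3: conclusion.} Neither side of \eqref{st} changes when $F$ is rotated. So \eqref{st} holds for all cylinder functions, and by approximation for arbitrary smooth $h_i$. Apply it to $F(\phi)H(\phi\circ\gamma)$, where $H$ is a cylinder function and $\gamma\to\infty$. The term where $\mathcal D$ falls on $H$ tends to zero, because $\int h^x\to0$. By Howe--Moore again, \eqref{st} holds conditionally on $\cI$.

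By stationarity, the analogous identity holds for every $\phi(x)$. Take $F$ to be a character of finitely many values of $\phi$. Then the conditional characteristic function $\varphi$ of these values satisfies $\nabla\varphi(y)=-\Sigma y\,\varphi(y)$ for some matrix $\Sigma$. So it is the characteristic function of a centered Gaussian.
\end{proof}

\subsection{A tilted Gaussian field}
Let $F$ be a real cylinder function of an $\R^k$-valued field. Let $O\in\mathrm O(M)$ act on the first $M$ indices $a$, and put $F_0=F-F\circ O$. Every Gaussian wave gives $F_0$ mean zero.

\begin{proposition}\label{tilt}
Fix $E$, $F_0$, $\delta>0$ and $C_0>0$. There is $\eta>0$ such that, with probability tending to one, every $u:Y\to\R^k$ with $\|u\|^2\le C_0A$ and $\|(\Delta-E)u\|^2\le C_0\eta^2A$ satisfies $\av{F_0(u\circ\pi_v)}\le\delta$.
\end{proposition}

\begin{proof}
Suppose not. Then for each small $\eta$, a violating $u$ exists with probability bounded below along a subsequence. We let $n\to\infty$ along it, and then let $\eta\to0$. Implied constants do not depend on $\eta$, once $n$ is large.

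\emph{Step 1: the tilt.} Let $\mathsf n$ be $\C^k$-valued white noise on $Y$, and let $z=E+i\eta$. Put
\[
\phi=\sqrt\eta\,G(z)\mathsf n,\qquad
\Psi=\eta\Big(LA\,\av{F_0(t_0\Re\phi\circ\pi_v)}-\|\phi\|^2\Big).
\]
By \eqref{weyl}, $\E_{\mathsf n}\|\phi\|^2=k\Tr\Im G\prec A$.

Suppose $u$ is a violating function on $Y$. Shifting $\mathsf n$ by $(\Delta-z)u/(t_0\sqrt\eta)$ shifts $t_0\phi$ by $u$. This shift has squared norm $O(\eta A/t_0^2)$. The Cameron--Martin formula and Jensen's inequality give
\[
\log\E_{\mathsf n}e^\Psi\ge\eta A\big(L(\delta-O(t_0))-O(t_0^{-2})\big).
\]
Fix $t_0$ small and then $L$ large, independently of $\eta$. Then $\mathcal Z=\E e^\Psi\ge e^{\eta AL\delta/2}$ for large $n$.

Let $\Q$ be the law of $(Y,v,\mathsf n)$ weighted by $e^\Psi/\mathcal Z$. This weight is at most $e^{O(g)}$. Relative entropy is non-negative, so $\E_\Q\Psi\ge\log\mathcal Z$. Therefore
\begin{equation}\label{Q}
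\E_\Q F_0(t_0\Re\phi\circ\pi_v)\ge\delta/2,\qquad\E_\Q\|\phi\|^2\prec A.
\end{equation}
So under $\Q$, the distribution $\phi\circ\pi_v$ has a stationary subsequential limit in law.

For $f\in C_c^\infty(\D)$, the quadratic form $A\av{|(\mathsf n,f^v)|^2}$ has bounded operator norm and trace $O(A)$. A small multiple of it has exponential moment $e^{O(A)}$. By Jensen's inequality, its $\Q$-mean is $O(A)$. Since $(\Delta-z)\phi=\sqrt\eta\,\mathsf n$, the limit is a square integrable wave.

We shall verify \eqref{score} for this wave. By Proposition \ref{stein}, its real part is then a mixture of Gaussian waves. This contradicts \eqref{Q}.

\emph{Step 2: derivatives.} We keep $\mathsf n$ fixed along $V$, which is allowed because area is preserved. Then $V\phi=-GB\phi$. Put $N=\int w|\phi|^2$ and $N_*=\int w_*|\phi|^2$. By \eqref{w}, $\E_\Q N_*\prec1$. We need three estimates.

First, \eqref{var} and \eqref{w} give
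\[
V\Psi=\Re(\phi,B\psi)+O(\eta N^{1/2}),\qquad\psi=\eta G(2\bar\phi-\psi_1),
\]
where $\psi_1$ is the $L^2$ gradient of $LA\av{F_0}$ with respect to $\Re\phi$. The function $\psi_1$ is bounded, and the error term comes from the variation of the covering maps. As $\eta G:L^2\to H^2$ is bounded, we get
\begin{equation}\label{e1}
|V\Psi|^2\prec N\Big(1+\int w|\nabla^2\psi|^2\Big),\qquad\E_\Q\int w|\nabla^2\psi|^2\prec1.
\end{equation}
In particular $\E_\Q|V\Psi|\prec1$. So Lemma \ref{ibp} applies to the law of $Y$ under $\Q$, and $\E_\Q[1-\chi]\prec\tau$.

Second, \eqref{Vw} and the transpose of \eqref{ell} give
\begin{equation}\label{e2}
|VN|\prec N\big(1+\|w^{1/2}Gw^{1/2}\|_{\rm op}\big)+N^{3/4}N_*^{1/4}.
\end{equation}
The operator norm is always $O(1/\eta)$. It is $O(1)$ if the injectivity radius at $v$ is large in terms of $\eta$. Indeed, $w$ is uniformly small outside a large ball, and inside it $G$ is close to $G_0(z)$. The weighted Hilbert--Schmidt norm of $G_0(z)$ is bounded uniformly in $\eta$. By (c), the remaining $v$ have probability tending to zero.

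Third, $V(\phi,f_a^v)=(\phi,(\nu f_a)^v-BGf_a^v)$ is always $O(N^{1/2}/\eta)$. At points of large injectivity radius, $Gf_a^v$ is close in $H^2$ to a truncation of $G_0(z)f_a$. So at these points, in our double limit,
\begin{equation}\label{e3}
V(\phi,f_a^v)=(\phi\circ\pi_v,\ \nu_0f_a-B_0G_0f_a)+o(N^{1/2}).
\end{equation}
The test function on the right is $O(e^{-5t/2})$, and it has finitely many Fourier modes. Its pairing with the limit wave $\phi$ is $(\mathbf a\phi)_a$.

\emph{Step 3: integration by parts.} Let $U'$ be a component of $\vartheta(N/T)(\phi,f_0^v)$, which is bounded. Let $F$ be a cylinder function of $\phi\circ\pi_v$. Apply \eqref{IBP} to $\Theta=\E_{\mathsf n}[U'Fe^\Psi]$. This gives
\[
\E_\Q[\chi U'\,VF]=\E_\Q\big[F\,(\sigma U'-\chi VU'-\chi U'V\Psi)\big].
\]
For fixed $T$ and $\tau$, the last factor is bounded in $L^2(\Q)$ by \eqref{e1}--\eqref{e3}. Pass to a joint limit of $\phi\circ\pi_v$, $\chi$ and $N$. By \eqref{e3}, we obtain \eqref{score} with $U=\E[\chi U'\mid\phi]$. As $T\to\infty$ and $\tau\to0$, this $U$ tends in $L^2$ to a component of $\phi_0=\rho^{-1/2}\phi(0)$.
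\end{proof}

\subsection{Proof of Theorem \ref{gauss}}
Fix $F_0,\delta,C_0$. Proposition \ref{tilt} at $E$ covers all sequences with $\|u\|^2\le C_0A$ whose limit energy is close to $E$. Finitely many such neighborhoods cover $I$, and the $f_a$ depend continuously on $E$. Apply a diagonal argument to a countable dense family of $(k,F_0,\delta,C_0)$. This gives sets $\mathcal G_n$ for which every limit wave is invariant under all the groups $\mathrm O(M)$.

By de Finetti's theorem, the $\phi_a$ are conditionally i.i.d. Freedman's theorem says that a rotation-invariant infinite real sequence is a mixture of i.i.d.\ centered Gaussian sequences \cite{Kal}. Apply it to each linear combination of the $k$ components. It follows that the limit is a mixture of Gaussian waves.

Finally, let $\mathcal A$ be the averaging operator of a fixed smooth, compactly supported, bi-rotation-invariant probability density on $\mathrm{PSU}(1,1)$. By (b), $\operatorname{Var}(\mathcal AF)\le(1-c_1)\operatorname{Var}F$ on $T^1Y$, with a uniform $c_1>0$. This passes to the limit for bounded continuous $F$, and then extends to all $F\in L^2$. So the limit is ergodic, and the mixture is trivial.\qed

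\section{The resolvent above the scale of a spacing}\label{s4}

From now on $E$ is uniform in $I$ and independent of $(Y,v)$. Define a symmetric matrix by
\[
K_{ab}(z)=(f_a^v,G(z)f_b^v)-(f_a,\Re G_0\,f_b).
\]
The same expression on the disc equals $i\Id$ at $z=E+i0$. Our goal here is the following.

\begin{theorem}\label{local}
Let $\eta=\eta_n(E)$ satisfy $\eta\to0$ and $A\eta\to\infty$, uniformly in $E$. Then $K(E+i\eta)\to i\Id$ in probability.
\end{theorem}

\subsection{Limits of the resolvent}
We now let $N$ and $N_*$ denote the squared Hilbert--Schmidt norms of $w^{1/2}Gw^{1/2}$ and $w_*^{1/2}Gw_*^{1/2}$. Lift $G$ to $\D$ by $\pi_v$. By \eqref{var} and unfolding,
\begin{equation}\label{VK}
VK_{ab}=(\nu f_a,Gf_b)+(f_a,G\nu f_b)+\int_\D e_0(\nabla Gf_a,\nabla Gf_b).
\end{equation}
Together with \eqref{Vw} and \eqref{ell}, this gives
\begin{equation}\label{VN}
|K_{ab}|^2+|VK_{ab}|\prec1+N,\qquad|VN|\prec(1+N)^{3/2}+N^{3/4}N_*^{1/4}.
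\end{equation}

We use the weak type inequality for Cauchy integrals \cite[Chapter II]{Ste}. If $\mu$ is a measure on $\R$ with values in a Hilbert space and total variation $|\mu|$, then
\begin{equation}\label{weak}
\Big|\Big\{E:\sup_{\eta>0}\Big\|\int\frac{d\mu(\lambda)}{\lambda-E-i\eta}\Big\|>t\Big\}\Big|\prec\frac{|\mu|}t.
\end{equation}

\begin{lemma}\label{tight}
The variable $\sup_{0<\eta\le1}\big(N_*^{1/2}+A^{-1}\Tr\Im G\big)(E+i\eta)$ exceeds $t$ with probability $O(1/t)$. In particular, $\sup_\eta N_*^{1/4}$ is uniformly integrable.
\end{lemma}

\begin{proof}
Recall \eqref{w}, and that the kernel of $(\Delta+1)^{-2}$ is bounded. So the eigenvalues above $1+\max I$ contribute $O(1)$. To the others, apply \eqref{weak} with the measures $\sum(w_*^{1/2}u_j)^{\otimes2}\delta_{\lambda_j}$ and $A^{-1}\sum\delta_{\lambda_j}$. Both have bounded total variation.
\end{proof}

\begin{lemma}\label{limit}
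Let $(Y,v,E,\eta)$ be random with $\eta\to0$. Assume that the law of $(Y,v,E)$ has bounded density with respect to the one above. Along a subsequence, the lifted kernel of $(G-G_0)(E+i\eta)$ converges in law to a kernel $R$ which is a wave in each variable. Jointly with this, $K$, $N$ and $VK$ converge, and in the limit:
\begin{enumerate}
\item $R=\sum(K-i\Id)_{ab}\,p_a\otimes p_b$;
\item $N$ is the integral of $|G_0+R|^2$ with weight $\cosh^{-3/2}t$ in each variable;
\item $VK$ becomes $\cV(K)=JK-KJ-C-KCK$.
\end{enumerate}
Here $(KCK)_{ab}$ means $-\int_\D e_0(\nabla K_a,\nabla K_b)$, where $K_a=\sum_lK_{al}p_l$.
\end{lemma}

\begin{proof}
Within the injectivity radius, $G(z)-G_0(z)$ solves the homogeneous equation in both variables. By Lemma \ref{tight}, it is therefore tight in $C^\infty_{\rm loc}$. Since $N_*$ is tight, the tails of $N$ and of the integral in \eqref{VK} are small in probability. This proves (1) and (2). It also shows that \eqref{VK} converges to the same expression with $\nu_0$ and $G_0+R$.

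The terms without $R$ cancel. Indeed, $G_0(z)[\nu_0,\Delta]G_0(z)=G_0(z)\nu_0-\nu_0G_0(z)$ on test functions when $\Im z>0$. The integration by parts here is valid because $\nu_0$ is smooth on the closed disc and tangent to the circle. Then let $\Im z\downarrow0$.

The other terms are $\mathbf aR+R\mathbf a^T-RCR$. Substituting $\mathbf a=J-iC$ and $R=K-i\Id$ gives (3).
\end{proof}

\begin{lemma}\label{alg}
Let $P$ be a random real matrix such that $\sum P_{ab}\,p_a\otimes p_b$ is a stationary kernel. If $CP+PC=0$ almost surely, then $P=0$.
\end{lemma}

\begin{proof}
By stationarity, $P$ also anticommutes with the rotation of $C$ by $\pi/4$. So it anticommutes with $C_+$ and $C_+^*$, and it commutes with $C_+^*C_+$ and $C_+C_+^*$. These two operators are diagonal in the Fourier basis. By Lemma \ref{model}, their entries are strictly decreasing functions of $|l+1|$ and of $|l-1|$ respectively. Together the entries determine $l$, so $P$ is diagonal.

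Thus the kernel is invariant under rotations about $0$. By stationarity and continuity, it is invariant under rotations about every point. So it is a multiple of $\omega$, and $P$ is scalar. As $C\ne0$, we get $P=0$.
\end{proof}

\subsection{A rigidity statement}
Define a function of $(Y,z)$ by
\[
\fm=\Big\langle\frac{\Im K_{00}}{1+\Im K_{00}}\Big\rangle.
\]
Fix $v'\in T^1Y$ and put $f=f_0^{v'}$. By \eqref{var} and \eqref{w},
\[
A\av{|D_{e_v}(f,Gf)|}\prec\|Gf\|+\|\nabla Gf\|^2\prec1+\Im(f,Gf)/\eta.
\]
The chain rule and an average over $v'$ give
\begin{equation}\label{Vm}
\av{|V\fm|}\prec\frac1{A\eta}.
\end{equation}

\begin{proposition}\label{rigid}
For each $n$, let $\eta_j(E)$ be finitely many scales, with $\eta_j\to0$ and $A\eta_j\to\infty$ uniformly. Let $\varpi_j(Y,E)\ge0$ be $C^1$ in $Y$, and assume that
\[
\sum_j\varpi_j\le1,\qquad\liminf_n\E\sum_j\varpi_j>0,\qquad\E\sum_j|V\varpi_j|\to0.
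\]
Assume also that $\frac14\le\fm(E+i\eta_j)\le\frac34$ wherever $\varpi_j>0$. Sample $(Y,v,E,j)$ with weight $\varpi_j$. Then $K(E+i\eta_j)\to i\Id$ and $\fm(E+i\eta_j)\to\frac12$ in probability.
\end{proposition}

\begin{proof}
\emph{Step 1: the imaginary part is scalar.} Put $y=\fm/(1-\fm)$. We claim that $\Im K-y\Id\to0$ in probability. By Lemma \ref{tight}, it is enough to treat deterministic sequences with $Y\in\mathcal G_n$, convergent $E$, and $\Tr\Im G\prec A$.

Let $u$ be the real Gaussian field on $Y$ with covariance $\mathbf 1_{\{|\Delta-E|\le\eta^{1/4}\}}\Im G$. This operator differs from $\Im G$ by at most $\eta^{1/2}$ in norm. With probability at least $\frac12$, the field $u$ satisfies the hypotheses of Theorem \ref{gauss}.

For a cylinder function $F$, the map $u\mapsto\av{F(u\circ\pi_v)}$ is $O(A^{-1/2})$-Lipschitz on $L^2(Y)$. By the Gaussian Poincar\'e inequality, its variance is $O(1/(A\eta))$. So the law of $u\circ\pi_v$, with $u$ averaged out, has only Gaussian waves as limits.

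Hence, along a subsequence, there is $y_0\ge0$ such that
\[
\big\langle\exp(-\tfrac12\,t^T\Im K\,t)\big\rangle\to\exp(-\tfrac12y_0|t|^2)
\]
for all finitely supported real vectors $t$. By the continuity theorem for Laplace transforms, $\Im K\to y_0\Id$ in probability. Then $y\to y_0$, and the claim follows.

\emph{Step 2: differentiating the constraint.} Pass to a limit as in Lemma \ref{limit}. It has the form $K=P+iy\Id$, with $P$ real and $\frac13\le y\le3$. Put $\Theta'=\Im K_{ab}-y\delta_{ab}$. Let $F$ be a smooth function of $E$ and of finitely many entries of $K$, bounded together with its derivatives. Apply \eqref{IBP} to
\[
\Theta=\sum_j\varpi_j\,\big(\vartheta(N/T)\,F\,\Theta'\big)(E+i\eta_j).
\]
On the support, $\Theta'$ is bounded and tends to zero in probability. By \eqref{VN} and Lemma \ref{tight}, $V(\vartheta(N/T)F)$ is uniformly integrable. The terms containing $V\varpi_j$ or $Vy$ tend to zero, by assumption and by \eqref{Vm}. So in the limit
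\[
\E[\chi\,\vartheta(N/T)\,F\,\Im\cV(K)_{ab}]=0.
\]
Let $\tau\to0$. As $F$ and $T$ are arbitrary, $0=\Im\cV(K)=-y(CP+PC)$. The weights do not depend on $v$, so the limit is stationary. Lemma \ref{alg} gives $P=0$.

We may now repeat the argument with $\Theta'=\Re K_{ab}$. It gives $0=\Re\cV(iy\Id)=(y^2-1)C$. Hence $y=1$.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
Fix $0<\delta<\frac1{12}$. Take a geometric sequence $\eta_0>\dots>\eta_l=\eta$ with ratio $1-\delta$, and write $\fm_j=\fm(E+i\eta_j)$. If $\eta_0\to0$ slowly enough, then $\fm_0\to\frac12$ by (c). Harnack's inequality gives $|\fm_j-\fm_{j-1}|\le\delta$.

Let $\beta$ be a smooth function with values in $[0,1]$, such that $\beta(x)=0$ for $|x-\frac12|\le\delta$ and $\beta(x)=1$ for $|x-\frac12|\ge2\delta$. For $j\ge1$ put
\[
\varpi_j=\beta(\fm_j)\prod_{i<j}\big(1-\beta(\fm_i)\big).
\]
Where $\varpi_j>0$, we have $\delta\le|\fm_j-\frac12|\le3\delta$. By \eqref{Vm},
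\[
\sum_j\av{|V\varpi_j|}\prec\sum_j\av{|V\fm_j|}\prec\frac1{A\eta}\to0.
\]
If $\E\sum\varpi_j$ stayed away from zero along a subsequence, this would contradict Proposition \ref{rigid}. So $\E\sum\varpi_j\to0$. The sum telescopes, and it follows that $|\fm_l-\frac12|\le2\delta$ with probability tending to one. Now apply Proposition \ref{rigid} to the single scale $\eta$, with weight $1-\beta(\fm_l)$. This weight tends to $1$ in probability.\qed

\section{The resolvent at the scale of a spacing}\label{s5}

We now write $K(\zeta)$ for $K(E+\zeta/(A\rho))$. Put
\[
x_j=A\rho(\lambda_j-E),\qquad\psi_{ja}=\sqrt{A\rho}\,(u_j,f_a^v).
\]
Then $\Xi_{Y,E}=\sum\delta_{x_j/\pi}$. We call the vector $\psi_j=(\psi_{ja})_a$ the \emph{mark} of $x_j$. We have
\begin{equation}\label{rep}
\begin{gathered}
K(\zeta)-K(\zeta')=\sum_j\psi_j\psi_j^T\Big(\frac1{x_j-\zeta}-\frac1{x_j-\zeta'}\Big),\\
\Im K(\zeta)=\sum_j\psi_j\psi_j^T\,\Im\frac1{x_j-\zeta}.
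\end{gathered}
\end{equation}
Integration in $E$ shows that, for fixed $T\ge1$ and large $n$,
\begin{equation}\label{tails}
\E\sum_{|x_j|\le T}(1+\psi_{ja}^2)\prec T,\qquad\E\sum_{|x_j|>T}\frac{1+\psi_{ja}^2}{x_j^2}\prec\frac1T.
\end{equation}

\subsection{Proof of Theorem \ref{berry}}
The function $f_0$ is radial. So $(u_j,f_0^v)$ equals $u_j(\pi_v0)$ times the spherical transform of $f_0$ at $\lambda_j$. This transform decays rapidly, and it equals $\rho^{-1/2}$ at $E$. Integrating in $E$ and using \eqref{weyl}, we get $\E\Im K_{00}(iW)\to1$ for each fixed $W$. Since $\Im K_{00}\ge0$, Theorem \ref{local} improves to
\begin{equation}\label{L1}
\lim_{W\to\infty}\limsup_{n\to\infty}\E\,|\Im K_{00}(iW)-1|=0.
\end{equation}
A single index with $|x_j|\le W$ and $\psi_{j0}^2\ge4W$ forces $\Im K_{00}(iW)\ge2$. Therefore
\[
\frac1{2W}\sum_{|x_j|\le W}\psi_{j0}^2\,\mathbf 1_{\{\psi_{j0}^2\ge4W\}}\le2\,|\Im K_{00}(iW)-1|.
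\]
Integrating in $E$ once more, we obtain
\[
\lim_{W\to\infty}\limsup_{n\to\infty}\frac1A\,\E\sum_{\lambda_j\in I}\int_{\{Au_j^2\ge8W\}}u_j^2=0.
\]
So for all but $o(g)$ indices, no $L^2$ mass is lost in the local limit of $\sqrt A\,u_j$. By Theorem \ref{gauss}, that limit is the Gaussian wave of variance one.\qed

\subsection{The microscopic limit}
Let $\cE_n\subset I$ be arbitrary measurable sets, and write $\mathbf 1_\cE=\mathbf 1_{\cE_n}(E)$. By \eqref{tails} and Lemma \ref{tight}, we can pass to a subsequence along which $E$, $\mathbf 1_\cE$, the marked points, $K(\cdot)$, $\chi$ and $\sigma$ converge jointly in law. We do this for countably many $\tau\to0$ at once.

By \eqref{tails}, the identities \eqref{rep} persist in the limit. A shift of $E$ by $O(1/A)$ changes its law by $o(1)$ in total variation. So the limit law of the marked points and $K$ is invariant under real translations. In particular, almost surely no $x_j$ equals $0$.

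\begin{lemma}\label{marks}
In the limit:
\begin{enumerate}
\item given $E$, $\mathbf 1_\cE$ and the points, the $\psi_{ja}$ are independent standard Gaussians;
\item given $E$, $\mathbf 1_\cE$ and the marked points, $\sigma$ has mean zero;
\item there is a function $m(\zeta)$, determined by the points, such that
\begin{equation}\label{K}
K(\zeta)=m(\zeta)\Id+\sum_j\frac{\psi_j\psi_j^T-\Id}{x_j-\zeta},\qquad\Im m(\zeta)=\sum_j\Im\frac1{x_j-\zeta}.
\end{equation}
Moreover $m(iW)\to i$ in probability as $W\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $Y\in\mathcal G_n$ and $E$. Apply Theorem \ref{gauss} to the vector of eigenfunctions with $|x_j|\le T$, whose length is tight. As $v$ varies, the vectors $(\psi_{ja})_j$ are asymptotically i.i.d.\ Gaussian, with some covariance $\Sigma$. Orthonormality and Fatou's lemma give $\Sigma\le\Id$. By Theorem \ref{berry}, the diagonal entries of $\Sigma$ equal $1$, outside a set of $(Y,E)$ of vanishing probability. Hence $\Sigma=\Id$. This proves (1), even conditionally on $(Y,E)$.

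For (2), let $F$ be a bounded continuous function of the marked points in a bounded window. Let $F_1,\dots,F_k$ be its values at $k$ shifts of $E$ of size $O(1/A)$, chosen so that the windows are disjoint. By the conditional form of (1), the functions $F_l-\av{F_l}$ are asymptotically orthogonal on $T^1Y$. Since $\av\sigma=0$, Bessel's inequality gives
\[
\limsup_n\sum_{l\le k}\E\,\av{F_l\,\sigma}^2\prec\tau^{-2}.
\]
As $\sigma$ does not depend on $E$, the $k$ terms are asymptotically equal. Letting $k\to\infty$ gives $\E\av{F\sigma}^2\to0$, which proves (2).

The first series in \eqref{K} converges in $L^2$, by (1) and \eqref{tails}. It tends to zero at $\zeta=iW$ as $W\to\infty$. Subtract it from $K$. By \eqref{rep}, the increments of the difference are scalar functions of the points. By Theorem \ref{local}, the difference tends to $i\Id$ at $iW$. This proves (3).
\end{proof}

\begin{lemma}\label{tail}
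At any fixed $\zeta=iy$ with $y>0$, the limit variable $N$ satisfies $\P(N\ge T)=o(T^{-1/2})$.
\end{lemma}

\begin{proof}
The kernel attached to $K-m\Id$ is stationary and square integrable. By Lemma \ref{limit}(2), it is enough to show that $\P(|m|>t)=o(1/t)$.

The function $\E[m/(m+it)]$ is holomorphic in $\zeta$ and invariant under real translations. So it is constant. Letting $\zeta\to i\infty$ shows that it equals $1/(1+t)$. Taking real parts, we get
\[
t\,\E\frac{|m|^2}{|m+it|^2}+\E\frac{t^2\Im m}{|m+it|^2}=\frac t{1+t}.
\]
By stationarity $\E\Im m$ does not depend on $\zeta$, so it is at least $1$ by Fatou's lemma. By Fatou's lemma again, the second term has lower limit at least $1$ as $t\to\infty$. So the first term tends to zero.
\end{proof}

\subsection{Unitary symmetry}
Let $K_M$ be the upper left $M\times M$ corner of $K$. Put $S_M=(K_M-i)(K_M+i)^{-1}$.

\begin{proposition}\label{unitary}
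For $M\ge2$, the law of $S_M(0)$ on the event $\{\mathbf 1_\cE=1\}$ is invariant under $S\mapsto USU^T$, for every $U\in\mathrm U(M)$ with $\det U=\pm1$.
\end{proposition}

\begin{proof}
We first work at $\zeta=iy$ with $y>0$. Consider $C^1$ functions $F$ of finitely many entries of $K$, bounded together with their derivatives. Let $\mathcal F$ consist of those for which some $t^TKt$ is bounded on the support of $F$, where $t$ is a finitely supported real unit vector. On this support $m$ is square integrable, by \eqref{K}. The kernel attached to $K-m\Id$ and its derivatives are bounded in $L^2$, uniformly on $\D\times\D$. Hence $dF\cdot\cV(K)$ is integrable for $F\in\mathcal F$.

Apply \eqref{IBP} to $\Theta=\mathbf 1_\cE\,\vartheta(N/T)F(K)$, and let $n\to\infty$. By \eqref{VN} and Lemmas \ref{tight} and \ref{limit},
\[
\big|\E\big[\mathbf 1_\cE\,\vartheta(N/T)\big(\chi\,dF\cdot\cV(K)-\sigma F\big)\big]\big|\prec T^{1/2}\,\P(N\ge T)+T^{-1/4}.
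\]
Let $T\to\infty$ and use Lemma \ref{tail}. The term with $\sigma$ vanishes by Lemma \ref{marks}(2). Then let $\tau\to0$. We get
\[
\E[\mathbf 1_\cE\,dF\cdot(JK-KJ-C-KCK)]=0\qquad(F\in\mathcal F).
\]

By Lemma \ref{marks}, the joint law of $(\mathbf 1_\cE,E,K)$ is invariant under $K\mapsto OKO^T$ for every finite orthogonal matrix $O$. The class $\mathcal F$ is invariant too. The preceding argument also allows any continuous function of $E$ as an extra factor in $\Theta$. So we may condition on $E$, and treat $J$ and $C$ as constant.

As $J$ is banded and antisymmetric, the term $JK-KJ$ has mean zero. Therefore
\begin{equation}\label{D}
\E[\mathbf 1_\cE\,dF\cdot(D+KDK)]=0\qquad(F\in\mathcal F)
\end{equation}
holds for $D=C$. By invariance it holds for $D=O^TCO-C$. This is a finite traceless symmetric matrix, and it is nonzero for a suitable $O$. The finite matrices $D$ satisfying \eqref{D} form a linear space that is stable under orthogonal conjugation. Each orthogonal group acts irreducibly on traceless symmetric matrices. So \eqref{D} holds for every finite traceless real symmetric $D$.

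Take $D$ of size $M$. By Lemma \ref{marks} there are infinitely many points, so $\Im K_M>0$. The Cayley transform takes the vector field $D+K_MDK_M$ to $i(DS+SD)$. This field generates the complete flow $S\mapsto e^{itD}Se^{itD}$, which preserves the law by \eqref{D}. The matrices $e^{itD}$ generate $\mathrm{SU}(M)$, and invariance under $\mathrm O(M)$ is already known. Finally let $y\downarrow0$. Almost surely $K_M(iy)$ tends to the real symmetric matrix $K_M(0)$.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{loop}}

\begin{proof}[Proof of Theorem \ref{main}]
We recover the points from $K_M(0)/M$ by means of \eqref{K}. Given the points, the terms with $|x_j|>T$ have mean squared Hilbert--Schmidt norm at most $2\sum_{|x_j|>T}x_j^{-2}$. For $|x_j|\le T$, the truncated vectors $\psi_j/\sqrt M$ become orthonormal as $M\to\infty$. The remaining scalar term is $O(1/M)$. So, away from zero, the spectrum of $K_M(0)/M$ converges in probability to $\{1/x_j\}$, with multiplicity.

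If $\theta_l$ are the eigenangles of $S_M(0)$, then the eigenvalues of $K_M(0)$ are $-\cot(\theta_l/2)$. Hence
\[
\sum_l\delta_{-M\theta_l/2\pi}\ \longrightarrow\ \Xi:=\sum_j\delta_{x_j/\pi}\qquad\text{in probability}.
\]

Suppose that $\{\mathbf 1_\cE=1\}$ has positive probability, and condition on it. Proposition \ref{unitary} with $U=e^{i\pi/M}\Id$ shows that the law of $\Xi$ is invariant under translation by $1$. Let $t$ be uniform in $[0,1]$ and independent of everything else. By the same proposition, $e^{2\pi it/M}S_M(0)$ is invariant under all of $\mathrm U(M)$. So it has the COE law. By \S\ref{s-sine}, the translate of $\Xi$ by $t$ is $\Sine$.

Take first $\cE_n=I$. Then $\Xi$ is stationary, so $\Xi$ itself is $\Sine$. Thus $\Xi_{Y,E}\to\Sine$ in law when both $Y$ and $E$ are random.

For general $\cE_n$, the conditional law of $\Xi$ is now absolutely continuous with respect to $\Sine$. It is also invariant under translation by $1$. As $\Sine$ is mixing, the two laws agree. Choose $\cE_n$ to be the set where $\E\Phi(\Xi_{Y,E})>\E\Phi(\Sine)$, and then its complement. This proves (2).

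For (1), consider the random probability measures $|I|^{-1}\int_I\delta_{\Xi_{Y,E}}\,dE$. Their means converge, so they are tight. Any limit is almost surely translation invariant, and its mean is the law of $\Sine$. That law is ergodic, hence extreme among invariant laws. So the limit equals it almost surely.

For (3), let $s_j$ be the unfolded spacings, and put $P_0(t)=\P(\Sine\cap[0,t]=\emptyset)$. Apply (1), on short subintervals of $I$, to the event that $[0,t]$ contains no point. Together with \eqref{weyl}, this gives
\[
\frac1{\#\{j:\lambda_j\in I\}}\sum_{\lambda_j\in I}(s_j-t)_+\to P_0(t)\qquad\text{in probability}.
\]
Both sides are convex in $t$, so the derivatives converge. The proportion of $s_j>t$ therefore tends to $-P_0'(t)$. This is the Gaudin--Mehta law \cite{Meh}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loop}]
Differentiate \eqref{mass} and use the resolvent form of the Selberg trace formula. With $z=-\kappa$, this gives
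\[
\frac d{d\zeta}|\mu_Y^\kappa|=\frac A{D_E}\,H(z),\qquad H(z)=\frac1A\int_Y\big(G(z)-G_0(z)\big)(y,y)\,dy.
\]
Let $f$ be continuous, compactly supported in $(\frac14,\infty)$, and equal to $1$ near $I$. Put
\[
\mu=f\cdot\Big(\frac1A\sum_j\delta_{\lambda_j}-\frac\rho\pi\,d\lambda\Big).
\]
By \eqref{weyl}, $H$ differs from the Cauchy integral of $\mu$ by $o(1)$, uniformly near $I$.

Apply \eqref{L1} on an interval whose interior contains the support of $f$, and average over $v$. Its proof works equally at height $W/A$. So the Poisson integral of $\mu$ at height $W/A$ tends to zero in $L^1(\R)$, in mean, as $n\to\infty$ and then $W\to\infty$. Apply \eqref{weak} to this Poisson integral. In the same double limit, $\frac d{d\zeta}|\mu_Y^\kappa|$ tends to zero in probability at $\zeta=iW$.

By Theorem \ref{main} and \eqref{tails}, the difference between the values at $\zeta$ and at $iW$ converges in law, locally uniformly in $\zeta$, to
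\[
\sum_{x\in\Sine}\Big(\frac1{x-\zeta}-\frac1{x-iW}\Big).
\]
The process $\Sine$ has unit intensity and logarithmic number variance. So the symmetric sum of $1/(x-iW)$ converges, and it tends to $i\pi$ in probability as $W\to\infty$. Letting $W\to\infty$ proves the theorem.
\end{proof}

\begin{thebibliography}{HHW}
\bibitem[ABL]{ABL} M. Abert, N. Bergeron and E. Le Masson, \emph{Eigenfunctions and random waves in the Benjamini--Schramm limit}, arXiv:1810.05601.
\bibitem[AW]{AW} M. Aizenman and S. Warzel, \emph{On the ubiquity of the Cauchy distribution in spectral problems}, Probab. Theory Related Fields 163 (2015).
\bibitem[BS]{BS} \'A. Backhausz and B. Szegedy, \emph{On the almost eigenvectors of random regular graphs}, Ann. Probab. 47 (2019).
\bibitem[BGS]{BGS} O. Bohigas, M.-J. Giannoni and C. Schmit, \emph{Characterization of chaotic quantum spectra and universality of level fluctuation laws}, Phys. Rev. Lett. 52 (1984).
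\bibitem[BO]{BO} A. Borodin and G. Olshanski, \emph{Infinite random matrices and ergodic measures}, Comm. Math. Phys. 223 (2001).
\bibitem[BH]{BH} P. Bourgade and J. Huang, \emph{Loop equations characterize random matrix statistics}, arXiv:2607.07617.
\bibitem[DE]{DE} A. Douady and C. Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. 157 (1986).
\bibitem[HHW]{HHW} Y. He, J. Huang and X. Wang, \emph{Bulk universality of random regular graphs}, arXiv:2610.08127.
\bibitem[Hel]{Hel} S. Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.
\bibitem[HW]{HW} J. Hou and Y. Wu, \emph{The total mass of Brownian loop measure of Riemann surfaces for large genus}, arXiv:2607.02168.
\bibitem[Hub]{Hub} J. Hubbard, \emph{Teichm\"uller theory and applications to geometry, topology, and dynamics}, Vol. 1, Matrix Editions, 2006.
\bibitem[Kal]{Kal} O. Kallenberg, \emph{Probabilistic symmetries and invariance principles}, Springer, 2005.
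\bibitem[Kra]{Kra} I. Kra, \emph{Automorphic forms and Kleinian groups}, Benjamin, 1972.
\bibitem[LW]{LW} G. Lawler and W. Werner, \emph{The Brownian loop soup}, Probab. Theory Related Fields 128 (2004).
\bibitem[LS]{LS} E. Le Masson and T. Sahlsten, \emph{Quantum ergodicity and Benjamini--Schramm convergence of hyperbolic surfaces}, Duke Math. J. 166 (2017).
\bibitem[LeW]{LeW} R. Lemonde and J. Wang, \emph{Brownian loops and the Selberg zeta function}, arXiv:2601.13086.
\bibitem[LuS]{LuS} W. Luo and P. Sarnak, \emph{Number variance for arithmetic hyperbolic surfaces}, Comm. Math. Phys. 161 (1994).
\bibitem[Meh]{Meh} M. L. Mehta, \emph{Random matrices}, 3rd ed., Elsevier, 2004.
\bibitem[OAI]{OAI} OpenAI, \emph{GOE bulk universality for fixed-degree random regular graphs}, preprint, 2026, github.com/openai/math.
\bibitem[Rat]{Rat} M. Ratner, \emph{The rate of mixing for geodesic and horocycle flows}, Ergodic Theory Dynam. Systems 7 (1987).
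\bibitem[Rud]{Rud} Z. Rudnick, \emph{GOE statistics on the moduli space of surfaces of large genus}, Geom. Funct. Anal. 33 (2023).
\bibitem[RW]{RW} Z. Rudnick and I. Wigman, \emph{On the central limit theorem for linear eigenvalue statistics on random surfaces of large genus}, J. Anal. Math. 151 (2023).
\bibitem[Sid]{Sid} Z. \v Sid\'ak, \emph{Rectangular confidence regions for the means of multivariate normal distributions}, J. Amer. Statist. Assoc. 62 (1967).
\bibitem[Ste]{Ste} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton, 1970.
\bibitem[Teo]{Teo} L.-P. Teo, \emph{The Weil--Petersson geometry of the moduli space of Riemann surfaces}, Proc. Amer. Math. Soc. 137 (2009).
\bibitem[Tro]{Tro} A. Tromba, \emph{Teichm\"uller theory in Riemannian geometry}, Birkh\"auser, 1992.
\bibitem[WX]{WX} Y. Wang and Y. Xue, \emph{The Brownian loop measure on Riemann surfaces and applications to length spectra}, Comm. Pure Appl. Math. 78 (2025).
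\end{thebibliography}

\end{document}
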